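\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}
\title[The Borel von Neumann--Day problem]{Treeable subrelations and the Borel von Neumann--Day problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

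\begin{abstract}
Gaboriau--Lyons have shown that the Bernoulli shift of a non-amenable group has a treeable subrelation which is not hyperfinite. Jiang--Wu recently found a non-amenable measure preserving equivalence relation in which each treeable subrelation becomes hyperfinite once a null set is discarded. We construct a countable Borel equivalence relation which is not hyperfinite, but in which every treeable Borel subrelation is hyperfinite, with no set discarded. This gives a negative answer to the Borel form of the von Neumann--Day problem. It also shows that the treeable relations do not form a basis for the non-hyperfinite countable Borel equivalence relations, even under weak Borel reducibility.

The main step is a theorem about null sets: every infinite finitely generated group has an extension, with locally finite kernel, which acts on a product of finite sets in such a way that all null subsets of a compact set of positive measure are uniformly amenable.
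\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

An equivalence relation $E$ on a standard Borel space $X$ is a \emph{countable Borel equivalence relation} if it is a Borel subset of $X^2$ and its classes are countable. It is \emph{hyperfinite} if it is an increasing union of Borel equivalence relations with finite classes. It is \emph{treeable} if its classes are the connected components of an acyclic Borel graph, which is then called a \emph{treeing} of $E$. A \emph{subrelation} of $E$ will mean a Borel equivalence relation contained in $E$.

Hyperfinite and treeable relations play the roles of amenable and free groups respectively. The von Neumann--Day problem, answered negatively by Ol'shanskii \cite{Ol80}, asked whether every non-amenable group has a non-amenable free subgroup. Its analogue for Borel equivalence relations is the following.

\begin{problem}\label{prob}
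Does every countable Borel equivalence relation which is not hyperfinite have a treeable subrelation which is not hyperfinite?
\end{problem}

We refer to \cite[\S 6.4]{JKL02} and \cite{Ke24} for the surrounding questions on treeability. Most of the work on Problem \ref{prob} concerns its measured version, in which $E$ preserves a probability measure and null sets are ignored (see \cite[Problem 28.14]{KM04} and \cite{GL09}). Gaboriau--Lyons \cite{GL09} gave a positive answer for the Bernoulli shift, over a non-atomic base, of any non-amenable group. Bowen \cite{Bo19} extended this to all nontrivial bases, and Bowen--Hoff--Ioana \cite{BHI18} to Bernoulli extensions of non-amenable equivalence relations. Very recently Jiang--Wu \cite[Theorem C]{JW26} answered the measured version negatively. Using the non-amenability of Thompson's group, they exhibit a non-amenable relation in which every treeable subrelation is hyperfinite almost everywhere.

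This does not decide Problem \ref{prob}. The exceptional null set depends on the subrelation, so the exceptional sets cannot simply be removed, and a theorem about one measure says nothing about a treeing which lives on a null set. Even control of all measures at once is not known to suffice, since it is open whether an amenable treeable relation must be hyperfinite (\cite[\S 6.4.C]{JKL02}, see also \cite{NV25}). We show that Problem \ref{prob} itself has a negative answer.

\begin{theorem}\label{thm:main}
There is a countable Borel equivalence relation $E$ which is not hyperfinite, such that every treeable subrelation of $E$ is hyperfinite. Moreover, $E$ is generated by a Borel action of a finitely generated residually finite group which preserves a probability measure.
\end{theorem}

A \emph{weak Borel reduction} from $E'$ to $E$ is a countable-to-one Borel map sending $E'$-related points to $E$-related points. Among countable Borel equivalence relations, inclusions and Borel reductions are both examples.

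\begin{corollary}\label{cor:basis}
Every treeable countable Borel equivalence relation with a weak Borel reduction to $E$ is hyperfinite. In particular, the non-hyperfinite countable Borel equivalence relations have no basis consisting of treeable relations, under either Borel reducibility or weak Borel reducibility.
\end{corollary}

Most of the paper is about null sets. Let a countable group $\Gamma$ act on $X$, on the right and in a Borel way. Call a Borel set $C\subseteq X$ \emph{uniformly amenable} if for every finite $D\subseteq\Gamma$ and $\epsilon>0$ there is a Borel assignment $x\mapsto\lambda_x$, $x\in C$, of a probability measure $\lambda_x$ on the orbit $x\Gamma$, such that
\[
\|\lambda_x-\lambda_{x\gamma}\|_1\leq\epsilon \quad\text{whenever } \gamma\in D \text{ and } x,x\gamma\in C .
\]
This is a form of the u-amenability of Naryshkin--Vaccaro \cite{NV25}, whose main theorem implies that treeable subrelations on such a set are hyperfinite. In \S\ref{sec:null} we prove the following.

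\begin{theorem}\label{thm:null}
Let $G$ be an infinite finitely generated group. There are a finitely generated group $\Gamma$, a surjection $\Gamma\to G$ with locally finite kernel, and finite $\Gamma$-sets $Y_1,Y_2,\dots$ with the following properties. The diagonal action on $X=\prod_jY_j$ is faithful, and if $\mu$ is the product of the uniform measures, then there is a compact set $X^\circ\subseteq X$ with $\mu(X^\circ)\geq\frac12$ such that
\begin{enumerate}
\item the stabilizer of each point of $X^\circ$ lies in the kernel of $\Gamma\to G$;
\item every $\mu$-null Borel subset of $X^\circ$ is uniformly amenable.
\end{enumerate}
\end{theorem}

The closest earlier result is due to Greb\'ik--Lutz \cite{GrL26}. Answering a question of Conley--Miller \cite{CM17}, they show that the action of a free group on a suitable tower of random lifts is hyperfinite with respect to every singular ergodic quasi-invariant measure. They also announce a Borel strengthening which uses \cite{NV25}. Their relations are treeable almost everywhere, and independent random lifts do not respect group relations. Theorem \ref{thm:null} allows arbitrary relations to be imposed, up to a locally finite kernel.

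The sets $Y_j$ are constructed in \S\ref{sec:finite}. We attach independent random values to the cells of a fine partition, so that a trajectory which meets distinct cells sees independent randomness. This device is used by Ab\'ert--Weiss \cite{AW13} and Tucker-Drob \cite{TD15} to approximate Bernoulli shifts inside a given action, where a second moment estimate is enough. Here the random values define the action itself, and we need an estimate in operator norm.

In \S\ref{sec:dense} we choose $G$. We arrange that every periodic graph of large degree over $G$ contains a finite subgraph with twice as many edges as vertices, which prevents a forest of large degree from being close to a periodic graph. (Finite graphs of large girth are placed in groups, and used as obstructions, in \cite{Gr03} and \cite{Wi11}.) This yields for our action the almost everywhere conclusion that \cite{JW26} obtains for a different one, and Theorem \ref{thm:null} takes care of the remaining null set. Two facts from group theory are proved in the appendices.

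\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Borel equivalence relations}\label{sub:borel}
We use the following facts about countable Borel equivalence relations from \cite{JKL02}. Treeability and hyperfiniteness pass to restrictions to Borel sets. If $E|B$ is hyperfinite, then so is the restriction of $E$ to the saturation of $B$. Consequently $E$ is hyperfinite as soon as the space is covered by countably many Borel sets on which $E$ is hyperfinite.

A Borel graph $T$ is \emph{u-amenable} if for every $\epsilon>0$ there is a Borel assignment of probability measures $\lambda_x$ on the component of $x$, with $\|\lambda_x-\lambda_y\|_1\leq\epsilon$ for all edges $\{x,y\}$.

\begin{theorem}[{\cite[Theorem 2 and Proposition 3.5]{NV25}}]\label{thm:NV}
If a countable Borel equivalence relation has a treeing which is an increasing union of u-amenable Borel graphs, then it is hyperfinite.
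\end{theorem}

\begin{corollary}\label{cor:NV}
If $C$ is uniformly amenable for a Borel action of $\Gamma$, then every treeable subrelation of the orbit relation restricted to $C$ is hyperfinite.
\end{corollary}

\begin{proof}
Enumerate $\Gamma=\{\gamma_0,\gamma_1,\dots\}$. Given a treeing $T$, let $T_n$ consist of its edges of the form $\{x,x\gamma_i\}$ with $i\leq n$. Take measures $\lambda_x$ for $D=\{\gamma_0,\dots,\gamma_n\}$ and $\epsilon$. As in \cite[Lemma 3.3]{NV25}, push $\lambda_x$ forward by $y\mapsto y\gamma_i$, where $i$ is least such that $y\gamma_i$ is in the $T_n$-component of $x$. This map depends only on the component, so $T_n$ is u-amenable.
\end{proof}

\subsection{Cost}\label{sub:cost}
Suppose that $E$ preserves a finite measure $\mu$ on $X$. The cost of a Borel graph is $\frac12\int\deg\,d\mu$, and $\mathrm{Cost}(E)$ is the infimum of the costs of Borel graphs generating $E$. Restricted measures are not normalized. We need two results from \cite{Ga00} (see also \cite{KM04}). If $E$ is treeable with infinite classes and $\mathrm{Cost}(E)\leq\mu(X)$, then $E$ is hyperfinite on an invariant conull set. If a Borel set $B$ meets every class, then $\mathrm{Cost}(E)=\mathrm{Cost}(E|B)+\mu(X\setminus B)$. When the classes are infinite, such sets $B$ exist with arbitrarily small measure.

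\subsection{Groups and actions}\label{sub:groups}
Throughout, $\F$ is the free group on a finite set $S$. A quotient $G=\F/N$ carries the word length $|\cdot|_G$, the left invariant word metric $d$, and the balls $B_G(r)$ about $1$. We use the same letter for an element of $\F$ and for its image when the quotient is understood. We call $G$ \emph{LEF} if for every $r$ there is a finite quotient $\F/N'$ with $N'\cap B_\F(r)=N\cap B_\F(r)$.

\medskip

{\bf Notation.} Let $W_r$ be the set of reduced words all of whose initial segments $u$ satisfy $|u|_G\leq r$, and let $K_r=N\cap W_r$. Thus $K_r$ is the fundamental group of the subgraph of the Cayley graph induced on $B_G(r)$. It is a finitely generated subgroup of $\F$, and $N$ is the increasing union of the $K_r$.

\medskip

{\bf Convention.} Actions of $\F$ and of $\Gamma$ are on the right. Hilbert spaces are real, and $\|\cdot\|$ applied to a matrix is the operator norm.

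\section{Finite actions with a spectral bound}\label{sec:finite}

\subsection{Statement}
For a finite set $I$ and an integer $R\geq1$, let $\mc M(I,R)$ be the set of functions $M:I\times I\times B_\F(R)\to[0,\infty)$ such that $M(i,i',w)=M(i',i,w^{-1})$ and the matrix $(\sum_wM(i,i',w))_{i,i'}$ has norm at most $1$. This is a compact set. For any $\F$-set $Y$ we obtain a self-adjoint operator on $\ell^2(I\times Y)$,
\[
(M_Y\xi)(i,y)=\sum_{i',w}M(i,i',w)\,\xi(i',yw).
\]
Applying Cauchy--Schwarz on each fiber shows that
\begin{equation}\label{eq:herz}
\|M_{Y'}\|\leq\|M_Y\| \quad\text{if there is an equivariant map } Y'\to Y.
\end{equation}
In particular $\|M_Y\|\leq1$. When $Y$ is finite, let $\Pi$ denote averaging over the $Y$ coordinate. It commutes with $M_Y$. Put $\xi^\perp=\xi-\Pi\xi$.

\begin{theorem}\label{thm:finite}
Let $G=\F/N$ be LEF, let $I$ be finite, and let $R\geq1$ and $\eta>0$. There are a nonempty finite $\F$-set $Y$ and a subset $Y^\circ$ with $|Y^\circ|\geq(1-\eta)|Y|$ such that
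\begin{enumerate}
\item the image of $K_R$ in $\Sym(Y)$ is an elementary abelian $2$-group;
\item no element of $B_\F(R)\setminus N$ fixes a point of $Y^\circ$;
\item for all $M\in\mc M(I,R)$ and all $\xi\in\ell^2(I\times Y)$ vanishing off $I\times Y^\circ$,
\[
\langle M_Y\xi^\perp,\xi^\perp\rangle\leq\|M_G\|^{1/20}\|\xi^\perp\|^2+\eta\|\xi\|^2 .
\]
\end{enumerate}
\end{theorem}

The value of the exponent is unimportant. What matters is that it does not depend on $I$ or $R$.

\subsection{A random action}\label{sub:random}
Put $L=2R$, and choose a finite quotient $Q$ of $\F$ with the same relations of length at most $12L$ as $G$. Replace $G$ by the image of $\F$ in $Q\times G$. This changes neither $K_R$ nor $B_\F(R)\setminus N$, and by \eqref{eq:herz} it does not increase $\|M_G\|$. We may therefore assume that there is a quotient map $G\to Q$, $g\mapsto\bar g$, whose kernel meets $B_G(12L)$ trivially. Then
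\begin{equation}\label{eq:iso}
d(\bar g,\bar h)=d(g,h)\quad\text{whenever } d(g,h)\leq6L .
\end{equation}

Let $t$ be a large even integer, and put
\[
\A=(\Z/2\Z)^{t^2},\qquad Y=\A^Q,\qquad \Sigma=\{y\in Y: y\text{ vanishes on }B_Q(L)\}.
\]
The group $Q$ acts on $Y$ on the left by $(qy)(q')=y(q^{-1}q')$. Let $f:S\times\A\to\Sigma$ be a uniformly random function. An \emph{edge} is a pair $e=(g,s)\in G\times S$, viewed as an edge of the Cayley graph from $g$ to $gs$. Define
\[
T_e\,y=y+\bar g\,f(s,y(\bar g)).
\]
This map reads the coordinate $\bar g$ and changes only coordinates at distance more than $L$ from $\bar g$. Hence $T_e$ is an involution, and $T_{(g,s)}$ commutes with $T_{(h,s')}$ when $d(\bar g,\bar h)\leq L$.

Let $\F$ act on $Y$ by $ys=\bar s^{-1}T_{(1,s)}y$ for $s\in S$. Note that $T_{(g,s)}=\bar g\,T_{(1,s)}\,\bar g^{-1}$. So if $e_1,\dots,e_m$ are the edges traversed, in either direction, by the path from $1$ which spells $w$, then
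\begin{equation}\label{eq:action}
yw=\bar w^{-1}\,T_{e_m}\cdots T_{e_1}\,y .
\end{equation}
If $w\in K_R$ then $\bar w=1$ and the path stays in $B_G(R)$. The maps $T_{(g,s)}$ with $g\in B_G(R)$ commute, so (1) holds for every $f$. If $w\in B_\F(R)\setminus N$ then $\bar w\neq1$ and none of the $T_{e_i}$ changes the coordinate $\bar w$, so $(yw)(1)=y(\bar w)$. Thus $w$ fixes at most $|Y|/|\A|$ points, and (2) can be ensured by discarding a proportion of $Y$ which tends to $0$ with $t^{-1}$. The rest of this section is devoted to (3).

\subsection{Chains}
We want to cancel repeated factors in \eqref{eq:action}. The edges which remain need not form a path, so we work with a more flexible notion. For $e=(g,s)$ let $\partial e=\{g\}\sd\{gs\}$.

\begin{definition}
A \emph{chain} from $c_0$ to $c_m$ is a sequence of edges $e_i=(g_i,s_i)$, $1\leq i\leq m$, called its \emph{letters}, together with finite sets $c_0,\dots,c_m\subseteq G$ of odd cardinality such that
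\[
c_i=c_{i-1}\sd\partial e_i\quad\text{and}\quad c_{i-1}\cup c_i\subseteq g_iB_G(L+1).
\]
A pair $i<j$ is \emph{cancelling} if $(\bar g_i,s_i)=(\bar g_j,s_j)$ and $d(\bar g_i,\bar g_l)\leq L$ for all $i<l<j$. A chain is \emph{reduced} if it has no cancelling pair.
\end{definition}

A path is a chain in which each $c_i$ is a singleton. Reversals, left translates, subintervals and concatenations of chains are chains. Since $c_i\neq\varnothing$, we always have $d(g_i,g_{i+1})\leq2L+2$.

\begin{lemma}\label{lem:cancel}
If $i<j$ is a cancelling pair then $e_i=e_j$, and deleting these two letters leaves a chain from $c_0$ to $c_m$.
\end{lemma}

\begin{proof}
We show by induction that $d(g_i,g_l)=d(\bar g_i,\bar g_l)\leq L$ for $i\leq l\leq j$. If this holds for $l-1$ then $d(g_i,g_l)\leq3L+2\leq 6L$, and \eqref{eq:iso} applies. The case $l=j$ gives $e_i=e_j$. For $i<l<j$, the deletion replaces $c_{l-1}$ and $c_l$ by their symmetric differences with $\partial e_i$, and $\partial e_i\subseteq g_lB_G(L+1)$.
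\end{proof}

Suppose that each letter of a chain is declared to be either \emph{tied} or \emph{free}. To \emph{run} the chain, choose $y_0\in Y$ uniformly and independently of $f$, and put
\[
a_i=(s_i,y_{i-1}(\bar g_i)),\qquad y_i=y_{i-1}+\bar g_i\sigma_i .
\]
Here $\sigma_i=f(a_i)$ if the $i$th letter is tied, and $\sigma_i$ is an independent uniform element of $\Sigma$ if it is free. We call $a_i$ the $i$th \emph{query}.

Given $f$ and the free $\sigma_i$, each step is an involution of $Y$ which preserves its own query. It follows that each $y_i$ is uniform and independent of $f$ and the free $\sigma_j$, and that a run read backwards is a run of the reversed chain with the same queries. Steps $i$ and $l$ commute when $d(\bar g_i,\bar g_l)\leq L$. So deleting a cancelling pair of tied letters does not change the states before or after the pair.

\begin{lemma}\label{lem:query}
Consider a chain of length $m\geq2$, with any choice of tied and free letters. If the chain is reduced, or if $e_1\neq e_m$, then $\PP(a_1=a_m)\leq m^2/|\A|$.
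\end{lemma}

\begin{proof}
Call $e_2,\dots,e_{m-1}$ the interior letters. Delete cancelling pairs of tied interior letters for as long as possible. This affects neither the first nor the last query, so we may assume that there are no such pairs. Under either hypothesis the pair $1<m$ is not cancelling, by Lemma \ref{lem:cancel}.

Start from $y_1$, which is uniform and independent of $f$, and note that $a_1=(s_1,y_1(\bar g_1))$. Reveal the values of $f$ only as the interior letters ask for them. This couples the run with one in which all interior letters are free, and the two agree unless two of the tied interior letters have equal queries in the free run. It is thus enough to show that, in the free run, $\PP(a_i=a_j)\leq1/|\A|$ for each pair $i<j$ which is not cancelling.

We may assume $s_i=s_j$. If $\bar g_i\neq\bar g_j$, then the difference of the two values read is $y_1(\bar g_i)-y_1(\bar g_j)$ plus a term independent of $y_1$, so it is uniform. If $\bar g_i=\bar g_j$, then some letter between them has $d(\bar g_i,\bar g_l)>L$, and this letter adds an independent uniform element of $\A$ to the coordinate $\bar g_i$.
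\end{proof}

\subsection{Freeing one letter}
For a real $Y\times Y$ matrix $\Phi$ put
\[
|\Phi|_1=\frac1{|Y|}\sum_{y,y'}|\Phi(y,y')|,\qquad
\|\Phi\|_*=\inf\{\|\Phi_0\|+|\Phi_1|_1:\Phi=\Phi_0+\Phi_1\}.
\]
Both are norms. If $\|\Phi\|_*<\beta\leq1$, choose a decomposition witnessing this, and discard each $y$ whose row or column in $\Phi_1$ has absolute sum greater than $\sqrt\beta$. The Schur test then gives
\begin{equation}\label{eq:discard}
\|\Phi|_{Y'\times Y'}\|\leq2\sqrt\beta\quad\text{for some }Y'\subseteq Y\text{ with }|Y'|\geq(1-2\sqrt\beta)|Y|.
\end{equation}

We also use the matrix Khintchine inequality \cite[Theorem 4.1.1]{Tr15}. It says that if $V_a$ are finitely many $Y\times Y$ matrices such that $\sum_aV_aV_a^T$ and $\sum_aV_a^TV_a$ have norm at most $v$, and $\varepsilon_a$ are independent uniform signs, then
\begin{equation}\label{eq:khin}
\E\Big\|\sum_a\varepsilon_aV_a\Big\|\leq\sqrt{2v\log(2|Y|)} .
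\end{equation}

A \emph{family} consists of finitely many chains, indexed by $\omega$, with weights $\nu(\omega)\geq0$ of total mass at most $1$. The chain $\omega$ goes from $\{1\}$ to a singleton $\{h_\omega\}$, and each of its letters is tied or free. The \emph{matrix} of the family is
\[
\Phi(y,y')=\sum_\omega\nu(\omega)\,\PP\big(\text{the run of $\omega$ ends at }\bar h_\omega y'\ \big|\ f,\ y_0=y\big).
\]
It depends on $f$, and its row and column sums are at most $1$.

\begin{lemma}\label{lem:free}
Let $n\geq2$ and $0<\alpha\leq1$, and assume $|\A|\geq4n^3/\alpha$. Consider a family of reduced chains of length at most $n$, in each of which one tied letter $e_\omega$ is marked. Suppose that for every edge $e$,
\[
\nu\{\omega:e_\omega=e\}\leq\alpha\quad\text{and}\quad\nu\{\omega:h_\omega^{-1}e_\omega=e\}\leq\alpha .
\]
Let $\Phi$ be the matrix of the family, and let $\Phi'$ be the matrix obtained after making the marked letters free. Then
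\[
\E\|\Phi-\Phi'\|_*\leq80\,n^2\alpha^{1/3}\log(2|Y|).
\]
\end{lemma}

\begin{proof}
A tuple $(\omega,y_0,\sigma_1,\dots,\sigma_m)$, where $m$ is the length of $\omega$, determines all states and queries without reference to $f$. The matrix $\Phi$ is a sum over these tuples, each contributing
\begin{equation}\label{eq:weight}
\nu(\omega)\prod_{i\text{ tied}}1_{\{f(a_i)=\sigma_i\}}\prod_{i\text{ free}}|\Sigma|^{-1}
\end{equation}
to the entry $(y_0,\bar h_\omega^{-1}y_m)$. The same is true of $\Phi'$, with the indicator at the marked letter replaced by $|\Sigma|^{-1}$. For a given tuple, let $a$ be the marked query and let $D$ be the set of queries at the other tied letters. Call the tuple \emph{simple} if $a\notin D$. Lemma \ref{lem:query}, applied to subintervals, shows that the non-simple tuples contribute to each of $\Phi$ and $\Phi'$ a matrix whose expected $|\cdot|_1$ norm is at most $n^3/|\A|$.

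Let $\Omega\subseteq S\times\A$ be a random set, independent of $f$, containing each point independently with probability $p=1/n$. Attach to each tuple the factor
\[
\chi=\frac{1_{\{a\in\Omega,\ D\cap\Omega=\varnothing\}}}{p(1-p)^{|D|}} .
\]
Then $0\leq\chi\leq3n$, and the mean of $\chi$ over $\Omega$ is $1$ for simple tuples and $0$ for the others. Let $U_a$ and $U'_a$ be the parts of $\Phi$ and $\Phi'$ coming from tuples with marked query $a$, with each contribution multiplied by $\chi$. By convexity,
\begin{equation}\label{eq:decouple}
\E\|\Phi-\Phi'\|_*\leq\alpha+\E\Big\|\sum_{a\in\Omega}(U_a-U'_a)\Big\|_* .
\end{equation}
Let $\mc F$ be the $\sigma$-algebra generated by $\Omega$ and the values of $f$ off $\Omega$. Given $\mc F$, the matrix $U_a$ is a function of $f(a)$ alone. So the $U_a$ are conditionally independent, and \eqref{eq:weight} gives $\E(U_a|\mc F)=U'_a$.

Put $\beta=\alpha^{2/3}$. Obtain $V_a$ from $U_a$ by replacing with zero every row and every column whose sum in $U_a$ exceeds $\beta$.

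\begin{claim}
$\E\sum_a|U_a-V_a|_1\leq36\,n^2\alpha^{1/3}$.
\end{claim}

\begin{proof}[Proof of Claim]
The sum of row $y$ of $U_a$ is at most $3n\,r_a(y)$, where
\[
r_a(y)=\sum_\omega\nu(\omega)\,\PP(\text{the marked query of $\omega$ is }a\mid f,\ y_0=y).
\]
The quantity $\E\,|Y|^{-1}\sum_{y,a}r_a(y)^2$ is the sum over $\omega,\omega'$ of $\nu(\omega)\nu(\omega')$ times the probability that the two marked queries agree. Here the chains are run with the same $f$ and $y_0$, and with independent free letters. The pairs with $e_\omega=e_{\omega'}$ have total weight at most $\alpha$. For any other pair, follow $\omega$ backwards from its marked letter to $\{1\}$, and then follow $\omega'$ up to its marked letter. This is a run of a chain of length at most $2n$ with distinct first and last letters, so Lemma \ref{lem:query} bounds the probability by $4n^2/|\A|\leq\alpha$. The quantity is therefore at most $2\alpha$.

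A row sum $r>\beta$ satisfies $r\leq r^2/\beta$, so the deleted rows contribute at most $18n^2\alpha/\beta$. The columns are treated in the same way, using the reversed chains translated by $h_\omega^{-1}$. These have the same queries, and their marked letters are $h_\omega^{-1}e_\omega$.
\end{proof}

Each $V_a$ is nonnegative with row and column sums at most $\beta$, and $\sum_aV_a$ has row and column sums at most $3n$. Hence the symmetric matrices $\sum_aV_aV_a^T$ and $\sum_aV_a^TV_a$ have row sums, and so norms, at most $3n\beta$. The $V_a$ are independent given $\mc F$. Symmetrization and \eqref{eq:khin} give
\[
\E\Big\|\sum_a\big(V_a-\E(V_a|\mc F)\big)\Big\|\leq2\sqrt{6n\beta\log(2|Y|)} .
\]
By the Claim, passing from $V_a$ to $U_a$ in this sum changes it by a matrix of expected $|\cdot|_1$ norm at most $72n^2\alpha^{1/3}$. The lemma now follows from \eqref{eq:decouple}.
\end{proof}

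\subsection{Proof of Theorem \ref{thm:finite}}
For a finitely supported measure $\nu$ on $\F$, of total mass $|\nu|$, let $\Phi_\nu(y,y')=\nu\{w:yw=y'\}$. In what follows $t\to\infty$, while $G$, $Q$ and $R$ are fixed.

\begin{lemma}\label{lem:mix}
Fix $0<\rho<1$. Let $\nu$ be a measure on $B_\F(Rt)$ with $|\nu|\leq1$, whose image in $G$ gives mass at most $\rho^t$ to each point. Then
\[
\E\big\|\Phi_\nu-|\nu|\Pi\big\|_*\leq e^{o(t)}\rho^{t/9},
\]
uniformly in $\nu$.
\end{lemma}

\begin{proof}
Put $n=Rt$, $k=\lceil\sqrt n\rceil$ and $\gamma=\rho^{t/3}$. For each $w$, apply Lemma \ref{lem:cancel} repeatedly to the path spelling $w$, to obtain a reduced chain from $\{1\}$ to $\{w\}$. By \eqref{eq:action}, $\Phi_\nu$ is the matrix of this family with all letters tied.

Divide a nonempty chain into segments as follows. Let $i_0=1$, and let $i_{l+1}$ be the least index $i>i_l$ with $d(g_{i_l},g_i)>2L$, for as long as there is one. All letters of the segment $[i_l,i_{l+1}]$ are based within $4L+2\leq6L$ of $g_{i_l}$, which we call the \emph{location} of the segment. A segment with at most $k$ letters is a \emph{window}. At most $n/k\leq k$ segments are not windows. So if we list $1$, then the locations of the windows in order, and then $w$, consecutive terms of the list are at distance at most $r=6L(k+3)$ in $G$. This also holds for an empty chain, since then $w=1$ in $G$.

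We now choose windows greedily, considering the words one at a time. Say that $x\in G$ is \emph{left full} if the words which have already received a window located at $x$ have mass at least $\gamma$. Say that $x$ is \emph{right full} if the words $w$ which have already received a window located at $wx$ have mass at least $\gamma$. Give the current word $w$ one of its windows whose location $x$ is not left full and for which $w^{-1}x$ is not right full, if it has such a window. Each word has mass at most $\gamma$, so none of the masses just mentioned ever exceeds $2\gamma$.

Let $D$ and $D'$ be the final sets of left full and right full points, with $1$ added to both. Each has at most $2/\gamma$ elements. If $w$ received no window, then its list lies in $D\cup wD'$, begins in $D$ and ends in $wD'$. Hence $w\in D\,B_G(r)\,(D')^{-1}$. The total mass of these words is at most
\[
4\gamma^{-2}|B_G(r)|\,\rho^t=e^{o(t)}\rho^{t/3}.
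\]
Removing them changes $\Phi_\nu-|\nu|\Pi$ by at most twice this amount in norm. We may thus assume that every word has received a window.

Let $\Phi^{(i)}$ be the matrix of the family in which the first $i$ letters of each chosen window (all of them, if there are fewer) are free. To pass from $\Phi^{(i-1)}$ to $\Phi^{(i)}$, apply Lemma \ref{lem:free} to the words whose window has an $i$th letter, with that letter marked. For large $t$ its hypotheses hold with $\alpha=2\gamma|B_G(6L)|$. Since $\log|Y|=O(t^2)$, summing over $i\leq k$ gives
\[
\E\|\Phi_\nu-\Phi^{(k)}\|_*\leq e^{o(t)}\rho^{t/9}.
\]

Finally, by \eqref{eq:iso} the first and last letters of a window are based more than $2L$ apart in $Q$. Every coordinate is therefore at distance more than $L$ from one of them. So a window whose letters are all free adds to the state an independent uniform element of $Y$. The later steps preserve the uniform distribution, and hence $\Phi^{(k)}=|\nu|\Pi$.
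\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
The maps $M\mapsto M_Y$ are Lipschitz, uniformly in the $\F$-set $Y$. By compactness there is a finite set $\mc N\subseteq\mc M(I,R)$, independent of $Y$, such that it suffices to prove (3) for $M\in\mc N$ with $\eta/2$ in place of $\eta$. The inequality is trivial when $\|M_G\|$ is $0$ or $1$, so we remove such $M$ from $\mc N$.

Let $M\in\mc N$ and $\rho=\|M_G\|$. The operator $M_Y^t$ is an $I\times I$ block matrix whose blocks have the form $\Phi_\nu$, with $\nu$ supported in $B_\F(Rt)$ and independent of $f$. The corresponding block of $M_Y^t\Pi$ is $|\nu|\Pi$. The mass $|\nu|$ is an entry of the $t$th power of $(\sum_wM(i,i',w))_{i,i'}$, so it is at most $1$. The mass which $\nu$ gives to a point of $G$ is an entry of $M_G^t$, so it is at most $\rho^t$. Thus Lemma \ref{lem:mix} applies.

The number of blocks, over all $M\in\mc N$, does not depend on $t$. By Markov's inequality there is a single $f$ for which each of them satisfies the bound of Lemma \ref{lem:mix}, up to a constant factor. Apply \eqref{eq:discard} to every block, and also discard the fixed points found in \S\ref{sub:random}. This leaves a set $Y^\circ$ with $|Y^\circ|=(1-o(1))|Y|$ which satisfies (2), and such that for $M\in\mc N$ and $\xi$ vanishing off $I\times Y^\circ$,
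\[
\langle M_Y^t\xi^\perp,\xi^\perp\rangle=\langle(M_Y^t-M_Y^t\Pi)\xi,\xi\rangle\leq e^{o(t)}\rho^{t/18}\|\xi\|^2 .
\]
Since $t$ is even, the spectral measure of $\xi^\perp$ gives the interval $[\rho^{1/20},1]$ mass at most $e^{o(t)}\rho^{t/18-t/20}\|\xi\|^2$. For large $t$ this is at most $\frac\eta2\|\xi\|^2$, which proves (3).
\end{proof}

\section{Null sets and the proof of Theorem \ref{thm:null}}\label{sec:null}

\subsection{The action}
By Proposition \ref{prop:LEF}, $G$ is a quotient of a finitely generated LEF group by a locally finite normal subgroup. Locally finite groups are closed under extensions, so we may assume that $G=\F/N$ is itself LEF.

Let $Z_0$ be a point. Given $Z_{j-1}$, let $Y_j^\circ\subseteq Y_j$ be provided by Theorem \ref{thm:finite} with $I=Z_{j-1}$, $R=j$ and $\eta=2^{-j-1}$, and let $Z_j=Z_{j-1}\times Y_j$. Put
\[
X=\prod_{j\geq1}Y_j,\qquad X^\circ=\prod_{j\geq1}Y_j^\circ,\qquad Z_m^\circ=\prod_{j\leq m}Y_j^\circ .
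\]
Then $\mu(X^\circ)\geq\frac12$. We write $x|j$ for the projection of $x$ to $Z_j$, and we identify a subset of $Z_j$ with its preimage in $X$ when convenient.

Let $\Gamma$ be the image of $\F$ in $\prod_j\Sym(Y_j)$. By Theorem \ref{thm:finite}(2), any element of $\F$ which fixes a point of $X^\circ$ lies in $N$. So $\Gamma$ maps onto $G$, and part (1) of Theorem \ref{thm:null} holds. The image of $K_r$ in $\prod_{j\geq r}\Sym(Y_j)$ is a finitely generated elementary abelian $2$-group. Hence $K_r$ has finite image in $\Gamma$, and the kernel of $\Gamma\to G$ is locally finite. It remains to prove part (2).

\subsection{Thin sets}
\begin{definition}
A set $A\subseteq Z_m^\circ$ is \emph{$(k,J)$-thin} if there are integers
\[
k\leq i_1<i_1'\leq i_2<i_2'\leq\dots\leq i_J<i_J'\leq m
\]
such that, for each $l$, the projection of $A$ to $Z_{i_l'}$ contains at most half of each fiber of $Z_{i_l'}\to Z_{i_l}$.
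\end{definition}

Fix $R\geq1$. For $A\subseteq Z_m$ let $\mc E(A)$ be the set of pairs $(z,w)$ with $w\in B_\F(R)$ and $z,zw\in A$. A measure on $\mc E(A)$ is \emph{symmetric} if it is invariant under $(z,w)\mapsto(zw,w^{-1})$. A \emph{section} over $A$ is a finitely supported function $u:A\times G\to[0,\infty)$. It is a \emph{unit section} if $\sum_gu(z,g)=1$ for all $z\in A$. For $(z,w)\in\mc E(A)$ put
\[
\nabla u(z,w)=\sum_{g\in G}|u(z,g)-u(zw,gw)| .
\]
The next lemma says that a set without almost invariant unit sections carries a random walk with a spectral gap. It is in the spirit of the equivalence of property A with uniform local amenability \cite{El21}.

\begin{lemma}\label{lem:dual}
Let $0<\theta<1$, and suppose that no unit section $u$ over $A$ has $\nabla u\leq2\theta$ on all of $\mc E(A)$. Then there is a symmetric probability measure $P$ on $\mc E(A)$, with first marginal $p$, such that for all finitely supported $v:A\times G\to\mathbb R$,
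\begin{equation}\label{eq:gap}
\sum_{z,w,g}P(z,w)\,v(z,g)\,v(zw,gw)\leq\Big(1-\frac{\theta^2}{128}\Big)\sum_{z,g}p(z)\,v(z,g)^2 .
\end{equation}
\end{lemma}

\begin{proof}
The vectors in $\mathbb R^{\mc E(A)}$ which dominate $\nabla u$ for some unit section $u$ form a convex set. Separate it from the set of vectors with all coordinates less than $2\theta$. We get a probability measure $P_0$ on $\mc E(A)$ with $\int\nabla u\,dP_0\geq2\theta$ for every unit section $u$. Since $\nabla u$ is symmetric we may take $P_0$ symmetric. Let $p_0$ be its first marginal.

For $B\subseteq A$ let $h(B)$ be the infimum of $\int_{\mc E(B)}\nabla u\,dP_0$ over unit sections over $B$. We have $h(A)>\theta p_0(A)$. Choose $A'\subseteq A$ minimal with $h(A')>\theta p_0(A')$, and note that $p_0(A')>0$. For $B\subseteq A'$, let $\partial B$ be the set of $(z,w)\in\mc E(A')$ such that exactly one of $z,zw$ lies in $B$. Joining sections gives $h(A')\leq h(B)+h(A'\setminus B)+2P_0(\partial B)$. By minimality,
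\begin{equation}\label{eq:level}
\theta p_0(B)\leq h(B)+2P_0(\partial B)\quad\text{for all }B\subseteq A'.
\end{equation}

Let $u$ be any section over $A'$. Put $b(z)=\sum_gu(z,g)$, and $\hat u=u/b$ where $b>0$. Then
\[
|b(z)-b(zw)|\leq\nabla u(z,w),\qquad \min\{b(z),b(zw)\}\,\nabla\hat u(z,w)\leq2\nabla u(z,w).
\]
Apply \eqref{eq:level} to $B=\{b>\tau\}$, bound $h(B)$ using $\hat u$, and integrate over $\tau>0$. This yields
\[
\theta\sum_{z\in A'}p_0(z)b(z)\leq4\int_{\mc E(A')}\nabla u\,dP_0 .
\]
Restrict $P_0$ to $\mc E(A')$, add mass at the pairs $(z,1)$ so that the first marginal becomes $p_0|A'$, and normalize. Call the result $P$. The last inequality holds for $P$ and $p$ as well, since $\nabla u(z,1)=0$.

Now take $u=v^2$. Write $\|v\|^2=\sum p(z)v(z,g)^2$ and $\mc D=\sum P(z,w)(v(z,g)-v(zw,gw))^2$. By Cauchy--Schwarz, $\theta\|v\|^2\leq8\,\mc D^{1/2}\|v\|$. So $\mc D\geq\theta^2\|v\|^2/64$, and the left side of \eqref{eq:gap} equals $\|v\|^2-\mc D/2$.
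\end{proof}

\begin{proposition}\label{prop:thin}
For all $R\geq1$ and $0<\theta<1$ there are $k$ and $J$ such that, for every $m$, every $(k,J)$-thin set $A\subseteq Z_m^\circ$ carries a unit section $u$ with $\nabla u\leq2\theta$ on $\mc E(A)$.
\end{proposition}

\begin{proof}
Put $\delta=\theta^2/128$. Choose $k\geq R$ and $J$ with
\[
2^{-k}\leq\delta/100\quad\text{and}\quad 2J^{-1}\log|B_\F(R)|\leq\delta/100 .
\]
Suppose that $A$ is a counterexample. Let $P$ be given by Lemma \ref{lem:dual}, and let $(\mathbf z,\mathbf w)$ be a random pair with law $P$. The conditional entropy $H(\mathbf w\mid\mathbf z|j)$ is nonincreasing in $j$ and lies between $0$ and $\log|B_\F(R)|$. So one of the $J$ pairs $i<i'$ witnessing thinness satisfies
\begin{equation}\label{eq:entropy}
H(\mathbf w\mid\mathbf z|i)-H(\mathbf w\mid\mathbf z|i')\leq\delta/200 .
\end{equation}

Let $p_j$ be the law of $\mathbf z|j$, and let $P_i$ be the law of $(\mathbf z|i,\mathbf w)$. For $j\geq i$ and $z\in Z_j$ define
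\[
M^{(j)}(z,zw,w)=\frac{P_i(z|i,w)}{\sqrt{p_i(z|i)\,p_i((zw)|i)}},
\]
with $0/0=0$, and let all other values of $M^{(j)}$ be $0$. Symmetry of $P_i$ and Cauchy--Schwarz give $M^{(i)}\in\mc M(Z_i,R)$. Applying \eqref{eq:gap} to functions of $(z|i,g)$ gives $\|M^{(i)}_G\|\leq1-\delta$, since this operator has nonnegative entries. For any $\F$-set $Y$ we have $M^{(j)}_Y=M^{(i)}_{Y_{i+1}\times\dots\times Y_j\times Y}$. So by \eqref{eq:herz},
\[
M^{(j)}\in\mc M(Z_j,R)\quad\text{and}\quad\|M^{(j)}_G\|\leq1-\delta\qquad\text{for all }j\geq i.
\]
Let $Y'=Y_{i+1}\times\dots\times Y_{i'}$, let $T=M^{(i)}_{Y'}$, acting on $\ell^2(Z_{i'})$, and let $\xi=\sqrt{p_{i'}}$. This is a unit vector which vanishes off $Z_{i'}^\circ$. We estimate $1-\langle T\xi,\xi\rangle$ in two ways.

For the upper bound, consider the $Y'$ coordinate of $\mathbf z$. Let $\kappa_z$ be its law given $\mathbf z|i=z$, and let $\kappa_{z,w}$ be its law given also $\mathbf w=w$. Then
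\[
1-\langle T\xi,\xi\rangle=\frac12\sum_{z,w}P_i(z,w)\sum_{y\in Y'}\Big(\sqrt{\kappa_z(y)}-\sqrt{\kappa_{zw}(yw)}\Big)^2 .
\]
Symmetry of $P$ gives $\kappa_{z,w}(y)=\kappa_{zw,w^{-1}}(yw)$. Insert the square root of this quantity between the two terms. Using $(a+b)^2\leq2a^2+2b^2$ and symmetry again, we get
\[
1-\langle T\xi,\xi\rangle\leq2\sum_{z,w}P_i(z,w)\big\|\sqrt{\kappa_{z,w}}-\sqrt{\kappa_z}\big\|_2^2 .
\]
The squared distance on the right is at most the relative entropy of $\kappa_{z,w}$ with respect to $\kappa_z$. The average of these relative entropies is the left side of \eqref{eq:entropy}. Hence $1-\langle T\xi,\xi\rangle\leq\delta/100$.

For the lower bound, let $\xi_j$ be the average of $\xi$ over the coordinates after $j$, for $i\leq j\leq i'$. These averaging operators commute with $T$. Each $\kappa_z$ is supported on at most half of $Y'$, so $\|\xi_i\|^2\leq\frac12$ by Cauchy--Schwarz. For $j>i$ the function $\xi_j$, viewed on $Z_j$, vanishes off $Z_{j-1}\times Y_j^\circ$. Theorem \ref{thm:finite}(3), applied to $M^{(j-1)}$, shows that $\zeta_j=\xi_j-\xi_{j-1}$ satisfies
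\[
\langle T\zeta_j,\zeta_j\rangle\leq(1-\delta/20)\|\zeta_j\|^2+2^{-j-1}.
\]
The vectors $\xi_i,\zeta_{i+1},\dots,\zeta_{i'}$ lie in orthogonal $T$-invariant subspaces and sum to $\xi$. Therefore
\[
1-\langle T\xi,\xi\rangle\geq\frac\delta{20}\sum_j\|\zeta_j\|^2-2^{-k}\geq\frac\delta{40}-\frac\delta{100}>\frac\delta{100},
\]
a contradiction.
\end{proof}

\begin{corollary}\label{cor:thin}
With $R,\theta,k,J$ as above, let $A\subseteq Z_m^\circ$ be $(k,J)$-thin, and view $A$ as a subset of $X$. There is a Borel assignment of probability measures $\lambda_x^A$ on $x\Gamma$, $x\in A$, with $\|\lambda^A_x-\lambda^A_{xw}\|_1\leq2\theta$ whenever $w\in B_\F(R)$ and $x,xw\in A$.
\end{corollary}

\begin{proof}
Let $u$ be as in Proposition \ref{prop:thin}, supported in $A\times D$ with $D$ finite. Choose a lift $\tilde g\in\Gamma$ of each $g\in G$. The elements $\tilde g\,w\,(\widetilde{gw})^{-1}$, for $g\in DB_G(R)$ and $w\in B_\F(R)$, lie in the kernel of $\Gamma\to G$. So they generate a finite group $\Gamma_0$, and $\Gamma_0\tilde gw=\Gamma_0\widetilde{gw}$ for such $g$ and $w$. Let $\pi_{x,g}$ be the law of $x\gamma^{-1}$, with $\gamma$ uniform in $\Gamma_0\tilde g$. Then $\pi_{xw,gw}=\pi_{x,g}$ for these $g$ and $w$. Hence $\lambda^A_x=\sum_gu(x|m,g)\,\pi_{x,g}$ satisfies $\|\lambda^A_x-\lambda^A_{xw}\|_1\leq\nabla u(x|m,w)$.
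\end{proof}

\subsection{From thin sets to null sets}
We cover a null set by sets which are small in prescribed blocks of coordinates, as in Bartoszy\'nski \cite{Ba88}. We then patch the measures of Corollary \ref{cor:thin} together using neighborhoods of random radius.

\begin{proof}[Proof of Theorem \ref{thm:null}(2)]
Let $C\subseteq X^\circ$ be a null Borel set. Fix $R\geq1$ and $0<\theta<1$, and take $k$ and $J$ from Proposition \ref{prop:thin}. For each $l$, cover $C$ by an open set of measure less than $2^{-l}$, written as a disjoint union of cylinders of level at least $l$. Collecting the cylinders by level, we obtain sets $U_n\subseteq Z_n$ with $\sum_n\mu(U_n)<\infty$ such that each point of $C$ lies in infinitely many $U_n$.

Put $r_i=\lceil2^{i+1}R/\theta\rceil$ for $i\geq0$. Choose $k=k_0<k_1<\cdots$ so that
\[
|B_\F(r_i)|\,|Z_{k_i}|\sum_{n>k_{i+1}}\mu(U_n)\leq\tfrac12 ,
\]
and let
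\[
C_i=\bigcup_{k_{i+1}<n\leq k_{i+2}}U_n,\qquad C_i^+=C_i\,B_\F(r_i).
\]
Each point of $C$ lies in infinitely many $C_i$. The set $C_i^+$ is a subset of $Z_{k_{i+2}}$ of measure at most $1/(2|Z_{k_i}|)$, so it contains at most half of each fiber of $Z_{k_{i+2}}\to Z_{k_i}$. For a set $\mathbf s$ of $2J$ indices let
\[
A(\mathbf s)=Z_m^\circ\cap\bigcap_{i\in\mathbf s}C_i^+,\qquad\text{where } m=k_{2+\max\mathbf s}.
\]
At least $J$ of the indices have the same parity, so $A(\mathbf s)$ is $(k,J)$-thin.

Let $d_i(x)\leq\infty$ be the least length of a word $w$ with $x\in C_iw$. Let $\tau_i$ be independent, with $\tau_i$ uniform in $\{0,\dots,r_i-1\}$. For $x\in C$ the set $\{i:d_i(x)\leq\tau_i\}$ is always infinite. Let $\mathbf s(x)$ consist of its first $2J$ elements. Then $x\in A(\mathbf s(x))$, and we may define
\[
\lambda_x=\sum_{\mathbf s}\PP(\mathbf s(x)=\mathbf s)\,\lambda_x^{A(\mathbf s)} .
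\]
This is a Borel assignment of probability measures. Suppose that $x,xw\in C$ with $w\in B_\F(R)$. Then $d_i(x)$ and $d_i(xw)$ are both infinite or differ by at most $R$, so
\[
\PP(\mathbf s(x)\neq\mathbf s(xw))\leq\sum_iR/r_i\leq\theta .
\]
By Corollary \ref{cor:thin}, $\|\lambda_x-\lambda_{xw}\|_1\leq4\theta$. As $R$ and $\theta$ were arbitrary, $C$ is uniformly amenable.
\end{proof}

\section{Dense finite subgraphs and the proof of Theorem \ref{thm:main}}\label{sec:dense}

\subsection{Property (D)}
A \emph{labelled graph} is a nonempty finite directed graph, with loops and multiple edges allowed, in which each edge carries an element of $\F$. Paths may traverse edges in either direction, and the label of a path is the corresponding product of labels and their inverses. An \emph{immersion} is a map of labelled graphs which preserves directions and labels, and is injective on the half-edges at each vertex. We write $\mathrm v(\Delta)$ and $\mathrm e(\Delta)$ for the numbers of vertices and edges of $\Delta$. Fix $b=2^{14}$.

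\begin{definition}
A quotient $G$ of $\F$ has \emph{property} (D) if for every labelled graph $\Delta$ with $\mathrm e(\Delta)\geq b\,\mathrm v(\Delta)$ there is a connected labelled graph $\Theta$ immersing in $\Delta$, with $\mathrm e(\Theta)\geq2\,\mathrm v(\Theta)$, such that the labelling homomorphism $\pi_1(\Theta)\to G$ has finite image.
\end{definition}

Since $\pi_1(\Theta)$ is finitely generated, (D) passes from $G$ to any quotient of $\F$ which maps onto $G$, compatibly with the generators, with locally finite kernel. By passing to a finite cover of $\Theta$ we may always make the image of $\pi_1(\Theta)$ trivial.

\begin{lemma}\label{lem:qc}
Let $\Lambda$ be a hyperbolic quotient of $\F$, and let $\Delta$ be a labelled graph with $\mathrm e(\Delta)\geq b\,\mathrm v(\Delta)$. There is a connected $\Theta$ immersing in $\Delta$, with $\mathrm e(\Theta)\geq2\,\mathrm v(\Theta)$, such that the image of $\pi_1(\Theta)$ in $\Lambda$ is a quasiconvex free subgroup (possibly trivial).
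\end{lemma}

\begin{proof}
Repeatedly deleting vertices of degree less than $b$ leaves a nonempty graph. After splitting vertices we may assume that all degrees in $\Delta$ lie in $[b,2b)$. Let $\tilde\Delta$ be the cover of $\Delta$ with vertices $(v,g)$, $g\in\Lambda$, in which an edge from $v$ to $v'$ with label $w$ lifts to edges from $(v,g)$ to $(v',gw)$. If $\tilde\Delta$ has a nonempty finite subgraph with at least twice as many edges as vertices, then a suitable component of it serves as $\Theta$, with trivial image.

Suppose not. By Hall's theorem and compactness, the edges of $\tilde\Delta$ can be reoriented so that all out-degrees are at most $2$. The adjacency operator is then $B+B^T$, where $B$ has row sums at most $2$ and column sums at most $2b$. So its norm is at most $4\sqrt b$. Choose $\kappa>0$ with $|B_\Lambda(\kappa m)|\leq2^m$ for all $m$. Call a path of length $m$ \emph{short} if its label lies in $B_\Lambda(\kappa m)$. In any cover of $\Delta$, the number of short paths of length $m$ from a given vertex is at most $\mathrm v(\Delta)\,2^m(4\sqrt b)^m$.

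Choose $m_0$ with $\mathrm v(\Delta)\sum_{m\geq m_0}2^{-m}\leq1$. In a hyperbolic space, a local quasigeodesic on a large enough scale is a global quasigeodesic \cite[Ch.~3, Th\'eor\`eme 1.4]{CDP90}. So there is $m_1\geq m_0$ with the following property: if a path has no short subpath with length in $[m_0,m_1]$, then the labels of its initial segments form a quasigeodesic in $\Lambda$, with constants independent of the path.

Take a finite cover $\hat\Delta$ of $\Delta$ of girth greater than $m_1$, and retain each edge independently with probability $8/b$. The expected number of retained edges is at least $4\,\mathrm v(\hat\Delta)$. A non-backtracking path of length at most $m_1$ has distinct edges. So the expected number of retained short non-backtracking paths with length in $[m_0,m_1]$ is at most
\[
\mathrm v(\hat\Delta)\,\mathrm v(\Delta)\sum_{m\geq m_0}\big(64/\sqrt b\big)^m\leq\mathrm v(\hat\Delta).
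\]
Delete one edge from each such path. For some outcome at least $3\,\mathrm v(\hat\Delta)$ edges remain, so some component $\Theta$ has $\mathrm e(\Theta)\geq2\,\mathrm v(\Theta)$. By the choice of $m_1$, the universal cover of $\Theta$ is quasi-isometrically embedded in $\Lambda$ by the labels. Hence the free group $\pi_1(\Theta)$ embeds in $\Lambda$ with quasiconvex image.
\end{proof}

\begin{proposition}\label{prop:group}
For a suitable finite set $S$, the group $\F$ has a non-amenable quotient with property \emph{(D)}.
\end{proposition}

\begin{proof}
Let $\Lambda_0$ be an infinite hyperbolic group with property (T), for instance a cocompact lattice in $\mathrm{Sp}(2,1)$, and let $S$ be a finite generating set. Enumerate the labelled graphs $\Delta_0,\Delta_1,\dots$ which satisfy $\mathrm e\geq b\,\mathrm v$. Given an infinite hyperbolic quotient $\Lambda_n$ of $\Lambda_0$, apply Lemma \ref{lem:qc} to $\Lambda_n$ and $\Delta_n$ to obtain $\Theta_n$. By Proposition \ref{prop:fill}, $\Lambda_n$ has an infinite hyperbolic quotient $\Lambda_{n+1}$ in which $\pi_1(\Theta_n)$ has finite image.

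The direct limit $G$ has property (D). It is infinite, since a finite limit would be finitely presented and hence equal to some $\Lambda_n$. As $G$ has property (T), it is not amenable.
\end{proof}

\subsection{Treeable subrelations on a conull set}

\begin{proposition}\label{prop:ae}
Let $\Gamma$ be a quotient of $\F$ with property \emph{(D)}, acting diagonally on a product $(X,\mu)$ of finite $\Gamma$-sets $Y_j$ with uniform measures. Then every treeable subrelation $E'$ of the orbit relation is hyperfinite on an $E'$-invariant conull Borel set.
\end{proposition}

\begin{proof}
Suppose not, and let $X_1$ be the union of the infinite $E'$-classes. By \S\ref{sub:cost}, we have $\mathrm{Cost}(E'|X_1)>\mu(X_1)$, and hence there is a Borel set $B$ with $\mathrm{Cost}(E'|B)>b\,\mu(B)$. Let $T$ be a treeing of $E'|B$. Orient and label its edges in a Borel way. This gives Borel sets $D_w\subseteq B$, $w\in\F$, such that $(x,w)\mapsto\{x,xw\}$ is a bijection from $\{(x,w):x\in D_w\}$ onto the edges of $T$. The cost of $T$ is $\sum_w\mu(D_w)$, so there is a finite set $W\subseteq\F$ with $\sum_{w\in W}\mu(D_w)>b\,\mu(B)$.

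Let $Z_j=Y_1\times\dots\times Y_j$, and let $\mu_z$ be $\mu$ conditioned on the cylinder $z\in Z_j$. Define a graph $\Delta_j$ as follows. Its vertices are the $z\in Z_j$ with $\mu_z(B)\geq\frac34$. For $w\in W$ it has an edge from $z$ to $zw$ labelled $w$ whenever $\mu_z(D_w)\geq\frac34$. Both ends of such an edge are vertices, because $D_w$ and $D_ww$ lie in $B$. By martingale convergence,
\[
\mathrm v(\Delta_j)/|Z_j|\to\mu(B),\qquad \mathrm e(\Delta_j)/|Z_j|\to\sum_{w\in W}\mu(D_w).
\]
Fix $j$ with $\mathrm e(\Delta_j)>b\,\mathrm v(\Delta_j)$. By (D) there is an immersion $\Theta\to\Delta_j$, $v\mapsto z_v$, where $\Theta$ is connected, $\mathrm e(\Theta)\geq2\,\mathrm v(\Theta)$, and all closed paths in $\Theta$ have trivial label in $\Gamma$.

Fix a vertex $o$ of $\Theta$, and let $\gamma_v\in\Gamma$ be the label of any path from $o$ to $v$. Choose $x$ with law $\mu_{z_o}$. Then $x\gamma_v$ has law $\mu_{z_v}$. Call an edge of $\Theta$ with initial vertex $v$ and label $w$ \emph{open} if $x\gamma_v\in D_w$. Each edge is open with probability at least $\frac34$. So for some $x$ at least $\frac32\mathrm v(\Theta)$ edges are open, and the open edges contain a cycle.

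The map $v\mapsto x\gamma_v$ sends open edges to edges of $T$. Distinct half-edges at a vertex of $\Theta$ differ in label or in direction, since this is true in $\Delta_j$. So distinct open half-edges at $v$ go to distinct edges of $T$. The cycle therefore maps to a non-backtracking closed walk in $T$, which is impossible.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:basis}}
Let $G$ be given by Proposition \ref{prop:group}, and let $\Gamma$, $X$, $\mu$ and $X^\circ$ be as constructed in \S\ref{sec:null}. The group $\Gamma$ is a residually finite quotient of $\F$ which maps onto $G$ with locally finite kernel, so it has property (D). Let $E$ be its orbit relation on the invariant Borel set $X_0=X^\circ\Gamma$. The normalized restriction $\mu_0$ of $\mu$ to $X_0$ is an invariant probability measure.

We first check that $E$ is not hyperfinite. Stabilizers of points of $X_0$ lie in the kernel of $\Gamma\to G$, so there is a well defined Borel cocycle $c:E\to G$ sending $(x,x\gamma)$ to the image of $\gamma$. Suppose that $E$ is the increasing union of finite Borel equivalence relations $E_n$. Then
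\[
a_n(g)=\int\frac{|\{y\in[x]_{E_n}:c(x,y)=g\}|}{|[x]_{E_n}|}\,d\mu_0(x)
\]
defines probability measures on $G$. For $s\in S$ we have $c(x,y)=s\,c(xs,y)$, and so
\[
\|a_n-sa_n\|_1\leq2\mu_0\{x:(x,xs)\notin E_n\}\to0 .
\]
This contradicts the non-amenability of $G$.

Next let $E'$ be a treeable subrelation of $E|X^\circ$. Extend it by equality to $X$ and apply Proposition \ref{prop:ae}. We obtain a null Borel set $C\subseteq X^\circ$ such that $E'$ is hyperfinite on $X^\circ\setminus C$. By Theorem \ref{thm:null} the set $C$ is uniformly amenable, so $E'|C$ is hyperfinite by Corollary \ref{cor:NV}. Hence $E'$ is hyperfinite.

Finally, let $E'$ be any treeable countable Borel equivalence relation with a weak Borel reduction $\psi$ to $E$. Composing with a Borel map which moves each point of $X_0$ into $X^\circ$ within its orbit, we may assume that $\psi$ takes values in $X^\circ$. By the Lusin--Novikov theorem, the domain of $\psi$ is a countable union of Borel sets $B_n$ on which $\psi$ is injective. Each $E'|B_n$ is treeable. Its image under $\psi$, extended by equality, is a treeable subrelation of $E|X^\circ$, and so is hyperfinite. By \S\ref{sub:borel}, $E'$ is hyperfinite. This proves Corollary \ref{cor:basis}, and the case in which $\psi$ is the identity completes the proof of Theorem \ref{thm:main}. \qed

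\medskip

On null sets we use treeability only through Theorem \ref{thm:NV}. This suggests the following.

\begin{question}
Is the restriction of $E$ to every $\mu_0$-null Borel set hyperfinite?
\end{question}

\appendix

\section{Locally finite extensions}\label{app:LEF}

Here we prove the fact used at the start of \S\ref{sec:null}. The argument is related to mod $2$ homology covers \cite{AGS12} and to the canonical completion of Haglund--Wise \cite{HW08}, but it uses no results about them.

\begin{proposition}\label{prop:LEF}
For every normal subgroup $N$ of $\F$ there is a normal subgroup $N'\subseteq N$ of $\F$ such that $\F/N'$ is LEF and $N/N'$ is locally finite.
\end{proposition}

Let $G=\F/N$, and let $W_r$ and $K_r$ be as in \S\ref{sub:groups}. Directly from the definitions,
\[
W_rW_{r'}\subseteq W_{r+r'},\qquad W_r^{-1}W_r\subseteq W_{2r},\qquad K_rW_r=W_r .
\]
Let $K_r^2$ be the subgroup of $K_r$ generated by squares. It has finite index in $K_r$. Call a normal subgroup $P$ of finite index in $\F$ \emph{$r$-faithful} if $P\cap W_r\subseteq N$.

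\begin{lemma}\label{lem:faithful}
Let $r\geq1$ and let $P$ be $15r$-faithful. For every $r'$ there is an $r'$-faithful subgroup $P'$ which contains $P\cap K_r^2$.
\end{lemma}

\begin{proof}
Let $Q=\F/P$. For $q\in Q$ and $g\in G$ write $[q,g]=(qK_{2r+1},g)$, where $qK_{2r+1}$ is a left coset of the image of $K_{2r+1}$ in $Q$. Put
\[
D(q,g)=\{[qv,gv]:v\in W_{2r+1}\}.
\]
This is a finite set. Let $\mc C$ be the finite set of all subsets of odd cardinality of $\bigcup\{D(q,g):q\in Q,\ |g|_G\leq r'\}$. For $s\in S$ and $|g|_G\leq r'$ define an involution of $\mc C$ by
\[
\sigma_{q,g,s}(c)=\begin{cases}c\sd\{[q,g]\}\sd\{[qs,gs]\}&\text{if }c\subseteq D(q,g),\\ c&\text{otherwise.}\end{cases}
\]
If $k\in K_{2r}$ then $kW_{2r+1}=W_{2r+1}$ and $s^{-1}ks\in K_{2r+1}$. It follows that
\begin{equation}\label{eq:inv}
\sigma_{qk,g,s}=\sigma_{q,g,s}\quad\text{for }k\in K_{2r}.
\end{equation}

\begin{claim}
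Let $q\in Q$ and $u_1,u_2\in W_r$. If $D(qu_1,g_1)$ meets $D(qu_2,g_2)$, then $g_2=g_1u_1^{-1}u_2$. In all cases $\sigma_{qu_1,g_1,s_1}$ and $\sigma_{qu_2,g_2,s_2}$ commute.
\end{claim}

\begin{proof}[Proof of Claim]
If the two sets are disjoint then the involutions have disjoint supports, since members of $\mc C$ are nonempty. Otherwise there are $v_1,v_2\in W_{2r+1}$ and $k\in K_{2r+1}$ with $qu_1v_1k=qu_2v_2$ in $Q$ and $g_1v_1=g_2v_2$ in $G$. Then
\[
u_1v_1kv_2^{-1}u_2^{-1}\in P\cap W_{11r+4}\subseteq N .
\]
So $u_1v_1=u_2v_2$ in $G$, which gives $g_2=g_1u$ for $u=u_1^{-1}u_2\in W_{2r}$. As $u$ and $us_2$ lie in $W_{2r+1}$, the points toggled by the second involution lie in $D(qu_1,g_1)$. Symmetrically, the points toggled by the first lie in $D(qu_2,g_2)$. Thus neither involution affects either of the conditions $c\subseteq D(qu_i,g_i)$, and they commute.
\end{proof}

Let $\tau_{q,s}=\prod_{|g|_G\leq r'}\sigma_{q,g,s}$. By the Claim, for fixed $q$ the maps $\tau_{qu,s}$, with $u\in W_r$ and $s\in S$, generate an elementary abelian $2$-group. Let $\F$ act on $Q\times\mc C$ by $(q,c)s=(qs,\tau_{q,s}c)$, and let $P'$ be the kernel of this action.

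For $k\in K_r$ we have $(q,c)k=(qk,\chi_q(k)c)$, where $\chi_q(k)$ is a product of maps $\tau_{qu,s}$ with $u$ an initial segment of $k$. If $k'\in K_r$ and $u\in W_r$ then $u^{-1}k'u\in K_{2r}$, so \eqref{eq:inv} gives $\tau_{qk'u,s}=\tau_{qu,s}$. Hence $\chi_{qk'}=\chi_q$, and $\chi_q$ is a homomorphism from $K_r$ to an elementary abelian $2$-group. This shows that $P\cap K_r^2\subseteq P'$.

By the Claim, the sets $D(q,g)$ for fixed $q$ are pairwise disjoint. So $\tau_{q,s}$ exchanges $\{[q,g]\}$ and $\{[qs,gs]\}$ whenever $|g|_G\leq r'$. By induction on length, each $w\in W_{r'}$ sends $(1,\{[1,1]\})$ to $(w,\{[w,w]\})$. If also $w\in P'$ then $w=1$ in $G$. Thus $P'$ is $r'$-faithful.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:LEF}]
Extend the partial permutations of $B_G(15)$ given by right multiplication by the generators to permutations. The kernel $P_1$ of the resulting action of $\F$ is $15$-faithful. Lemma \ref{lem:faithful} now gives $15r$-faithful subgroups $P_r$ with $P_r\cap K_r^2\subseteq P_{r+1}$. Since the groups $K_r^2$ increase, $P_r\cap K_r^2\subseteq P_n$ for all $n\geq r$.

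Let $N'$ be the limit in $2^\F$ of a subsequence of $(P_n)$. It is a normal subgroup, and $\F/N'$ is LEF. We have $N'\subseteq N$ because $\F=\bigcup_rW_r$. Finally $N'$ contains $P_r\cap K_r^2$, which has finite index in $K_r$, so $N/N'$ is locally finite.
\end{proof}

\section{Making a quasiconvex subgroup finite}\label{app:fill}

Agol--Groves--Manning show that a quasiconvex virtually special subgroup of a hyperbolic group has finite image in a suitable hyperbolic quotient. We need the quotient to be infinite. The following is the induction step in their proof of \cite[Theorem A.1]{Ag13}, which rests on Wise's malnormal special quotient theorem.

\begin{theorem}[{\cite[Appendix]{Ag13}}]\label{thm:AGM}
Let $K$ be an infinite quasiconvex virtually special subgroup of a hyperbolic group $\Lambda$. Then $\Lambda$ is hyperbolic relative to a finite family $\mc P$ of subgroups, each commensurable with a subgroup of a conjugate of $K$, with the following property. For every finite set $D\subseteq\Lambda\setminus\{1\}$ there are normal subgroups $N_P$ of finite index in $P$, $P\in\mc P$, disjoint from $D$, such that $\Lambda/\langle\!\langle\bigcup_PN_P\rangle\!\rangle$ is hyperbolic, and the image of $K$ in it is quasiconvex, virtually special, and of strictly smaller height.
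\end{theorem}

We need only the following about the terms involved. The height of a quasiconvex subgroup is a nonnegative integer. Finitely generated free groups are virtually special. An infinite finitely generated virtually special group does not have property (T), since it virtually embeds in a right-angled Artin group and hence virtually maps onto $\Z$.

\begin{proposition}\label{prop:fill}
Let $\Lambda$ be an infinite hyperbolic group with property \emph{(T)}, and let $K$ be a quasiconvex virtually special subgroup. Then $\Lambda$ has an infinite hyperbolic quotient in which $K$ has finite image.
\end{proposition}

\begin{proof}
We use induction on the height, and we may assume that $K$ is infinite. Since property (T) passes to quotients, it is enough to choose $D$ in Theorem \ref{thm:AGM} so that the quotient is infinite.

The group $K$ has infinite index, as otherwise it would have property (T). So the members of $\mc P$ are proper subgroups. By \cite[Corollaries 1.7 and 4.5]{Os06} there is an infinite virtually cyclic subgroup $C$ such that $\Lambda$ is hyperbolic relative to $\mc P\cup\{C\}$. By the Dehn filling theorem \cite[Theorem 1.1]{Os07}, there is a finite set $D\subseteq\Lambda\setminus\{1\}$ such that, whenever normal subgroups of the peripheral subgroups are chosen disjoint from $D$, the corresponding peripheral quotients embed in the quotient of $\Lambda$ by their normal closure. Use this $D$ in Theorem \ref{thm:AGM}, and choose the trivial subgroup of $C$. Then $C$ embeds in $\Lambda/\langle\!\langle\bigcup_PN_P\rangle\!\rangle$.
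\end{proof}

\begin{thebibliography}{AGS12}

\bibitem[AW13]{AW13} M. Ab\'ert and B. Weiss, \emph{Bernoulli actions are weakly contained in any free action}, Ergodic Theory Dynam. Systems 33 (2013).

\bibitem[Ag13]{Ag13} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013), 1045--1087.

\bibitem[AG\v S12]{AGS12} G. Arzhantseva, E. Guentner and J. \v Spakula, \emph{Coarse non-amenability and coarse embeddings}, Geom. Funct. Anal. 22 (2012).

\bibitem[Ba88]{Ba88} T. Bartoszy\'nski, \emph{On covering of real line by null sets}, Pacific J. Math. 131 (1988).

\bibitem[Bo19]{Bo19} L. Bowen, \emph{Finitary random interlacements and the Gaboriau--Lyons problem}, Geom. Funct. Anal. 29 (2019).

\bibitem[BHI18]{BHI18} L. Bowen, D. Hoff and A. Ioana, \emph{von Neumann's problem and extensions of non-amenable equivalence relations}, Groups Geom. Dyn. 12 (2018).

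\bibitem[CM17]{CM17} C. Conley and B. Miller, \emph{Measure reducibility of countable Borel equivalence relations}, Ann. of Math. 185 (2017).

\bibitem[CDP90]{CDP90} M. Coornaert, T. Delzant and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem[El21]{El21} G. Elek, \emph{Uniform local amenability implies Property A}, Proc. Amer. Math. Soc. 149 (2021).

\bibitem[Ga00]{Ga00} D. Gaboriau, \emph{Co\^ut des relations d'\'equivalence et des groupes}, Invent. Math. 139 (2000).

\bibitem[GL09]{GL09} D. Gaboriau and R. Lyons, \emph{A measurable-group-theoretic solution to von Neumann's problem}, Invent. Math. 177 (2009).

\bibitem[GrL26]{GrL26} J. Greb\'ik and P. Lutz, \emph{Measure hyperfiniteness and lossless expansion}, arXiv:2612.23305.

\bibitem[Gr03]{Gr03} M. Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. 13 (2003).

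\bibitem[HW08]{HW08} F. Haglund and D. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem[JKL02]{JKL02} S. Jackson, A. S. Kechris and A. Louveau, \emph{Countable Borel equivalence relations}, J. Math. Log. 2 (2002).

\bibitem[JW26]{JW26} B. Jiang and W. Wu, \emph{Thompson's group factor and the von Neumann--Day problem}, arXiv:2612.20580.

\bibitem[Ke24]{Ke24} A. S. Kechris, \emph{The theory of countable Borel equivalence relations}, Cambridge University Press, 2024.

\bibitem[KM04]{KM04} A. S. Kechris and B. Miller, \emph{Topics in orbit equivalence}, Lecture Notes in Math. 1852, Springer, 2004.

\bibitem[NV25]{NV25} P. Naryshkin and A. Vaccaro, \emph{Hyper-u-amenability and hyperfiniteness of treeable equivalence relations}, arXiv:2507.07891.

\bibitem[Ol80]{Ol80} A. Yu. Ol'shanskii, \emph{On the question of the existence of an invariant mean on a group}, Uspekhi Mat. Nauk 35 (1980).

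\bibitem[Os06]{Os06} D. Osin, \emph{Elementary subgroups of relatively hyperbolic groups and bounded generation}, Internat. J. Algebra Comput. 16 (2006).

\bibitem[Os07]{Os07} D. Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. 167 (2007).

\bibitem[Tr15]{Tr15} J. Tropp, \emph{An introduction to matrix concentration inequalities}, Found. Trends Mach. Learn. 8 (2015).

\bibitem[TD15]{TD15} R. Tucker-Drob, \emph{Weak equivalence and non-classifiability of measure preserving actions}, Ergodic Theory Dynam. Systems 35 (2015).

\bibitem[Wi11]{Wi11} R. Willett, \emph{Property A and graphs with large girth}, J. Topol. Anal. 3 (2011).

\end{thebibliography}

\end{document}
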